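# The global non-tempered Gan–Gross–Prasad conjecture for unitary groups: from periods to relevance and central values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Bessel and Fourier–Jacobi periods of two arbitrary discrete automorphic representations of unitary groups. We prove that a non-zero period forces the two Arthur parameters to be relevant and the associated central $L$-value to be non-zero. This is one direction of the global non-tempered conjecture of Gan, Gross and Prasad. We also show that the existence clause of that conjecture fails for $U_4\times U_3$. The proofs use a theta correspondence attached to any conjugate self-dual cuspidal representation of a general linear group.

## 1. Introduction

### 1.1. Arthur parameters and periods

**1.1.1.** The global Gan–Gross–Prasad conjecture [GGP12] is known for unitary groups when the parameters are generic. See [BPCZ] for corank one, Beuzart-Plessis and Chaudouard [BPC] for all Bessel periods, and [BLX] for Fourier–Jacobi periods. This paper concerns its extension [GGP20] to the whole discrete spectrum.

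**1.1.2. Arthur parameters.** — Let $E/F$ be a quadratic extension of number fields. For a unitary cuspidal representation $\tau$ of $GL_a(\mathbb A_E)$ and $b\ge0$, put
$$\tau[b]=\tau|\cdot|^{(1-b)/2}+\dots+\tau|\cdot|^{(b-1)/2},\qquad \tau[-b]=-\tau[b].$$
We call $\tau[b]$ a *block of size* $b$. A *discrete parameter* is a sum of distinct blocks of positive size, with each $\tau$ conjugate self-dual. It is determined by its *support*, the underlying sum of cuspidal representations.

Let $V$ be a Hermitian space. Every irreducible subrepresentation of $L^2([U(V)])$ has a discrete parameter, which gives its infinitesimal character and almost all its Satake parameters ([Mok], [CZ], [Shi]; the weighted fundamental lemma they require is proved in [HD]). We denote by $\mathcal A_M(V)$ the space of square-integrable smooth automorphic forms with parameter $M$, and call such forms *discrete*.

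**1.1.3. Genuine functions.** — Theta series are functions on a metaplectic cover of $U(V)(\mathbb A)$. This cover is split by a Hecke character $\mu$, and it splits canonically at the split places. We allow genuine functions everywhere and use the canonical splitting to define their parameters. This amounts to a twist by $\mu$, which will not appear again.

**1.1.4. Periods.** — A *pair of corank* $\ell\geq0$ consists of spaces $V\supset V'$ and a nilpotent $f\in\mathfrak u(V)$ that vanishes on $V'$ and has one Jordan block of size $\ell$ on its complement. The block is specified by a Hermitian line, which we also choose when $\ell=0$. The opposite pair $(V',V)$ has corank $-\ell$.

Let $D_\ell\varphi$ be the coefficient of $\varphi$ attached to $f$ (§2.2.1). Thus $D_1$ is restriction to $U(V')$, and $D_0$ is multiplication by a theta series. The period is
$$\mathcal P(\varphi,\varphi')=\int_{[U(V')]}D_\ell\varphi(g)\,\overline{\varphi'(g)}\,dg.$$
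It is the Bessel period for odd $\ell$ and the Fourier–Jacobi period for even $\ell$. It converges absolutely for discrete forms (§2.2.4).

### 1.2. The non-tempered conjecture

**1.2.1.** A pair $(M,N)$ of parameters is *relevant* if there are sums of cuspidal representations $A_k,B_k$, necessarily unique, such that
$$M=\sum_{k\ge0}A_k[k+1]+B_k[k],\qquad N=\sum_{k\ge0}A_k[k]+B_k[k+1].$$
In that case the ratio $L(M,N,s)$ of [GGP20, §9] is holomorphic at $s=0$. It is non-zero there exactly when
$$L(\tfrac12,A_k\times B_k^\vee)\neq0\quad\text{for all }k\ge 0,\tag{L}$$
where the $L$-functions are complete. For unitary groups, [GGP20, Conjecture 9.1] makes two predictions.

* (a) The period is non-zero on a given pair of discrete representations if and only if $(M,N)$ is relevant, (L) holds, and there is a non-zero invariant functional at every place.
* (b) If $(M,N)$ is relevant and (L) holds, the period is non-zero on some pair with these parameters, on some relevant pure inner form.

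**Theorem 1.2.2.** *Let $(V,V')$ be a pair of any corank, and let $M,N$ be discrete parameters. If $\mathcal P$ is non-zero on $\mathcal A_M(V)\times\mathcal A_N(V')$, then $(M,N)$ is relevant and* (L) *holds.*

**Theorem 1.2.3.** *For every $E/F$ there are discrete parameters $M$ of $U_4$ and $N$ of $U_3$ that are relevant and satisfy* (L), *and such that $\mathcal P$ vanishes on $\mathcal A_M(V)\times\mathcal A_N(V')$ for every pair $(V,V')$.*

**Remarks 1.2.4.**

1. The local condition in (a) is obviously necessary. So Theorem 1.2.2 is the "only if" part of (a), and Theorem 1.2.3 disproves (b). We do not prove the "if" part of (a).
2. No temperedness, regularity or cuspidality is assumed. From the endoscopic classification, Theorem 1.2.2 uses only §1.1.2.
3. For generic parameters this direction was known; see also [IY], [JZ]. Boisseau [Boi] proved the non-tempered conjecture for general linear groups. Haan and Kwon [HK] treat families in which one member is a trivial or Weil representation.
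4. Relevance does not follow from the local results of [Gur], [Cha] or [CCW]. For instance, the symmetric square of a cusp form on $PGL_2$ contains the trivial character at every unramified place, but not globally.

### 1.3. A theta correspondence attached to $\tau$

Ginzburg [Gin] and Jiang [Jia] proposed to realize the transfer $M\mapsto M+\tau[b]$ by kernels that are Fourier coefficients of forms with parameter $\tau[m]$. For $a=1$ this is the usual theta correspondence. We prove two properties of these kernels.

* If $\tau[b]$ is a block of maximal size of $M$, the lifts are dense in $\mathcal A_M(V)$ (Proposition 4.2.1).
* A seesaw identity holds in every corank (Proposition 3.4.1).

Together they remove $\tau[b]$ from $M$ and $\tau[b-1]$ from $N$ while keeping the period non-zero. To obtain (L), we enlarge all the blocks until the central value can be read off intertwining operators for general linear groups.

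The first property extends work of Kudla and Rallis [KR] and uses the notion of rank due to Howe [How]. The regularization also follows [KR]. Changing the corank by Eisenstein series is the idea of [BPC]. The root exchanges are those of [GRS], in the form given in [GGS] and [GGKPS].

### 1.4. Organization of the paper

Section 2 contains preliminaries on exponents and Fourier coefficients. The kernels are studied in Section 3, and the density of the lifts in Section 4. The two theorems are proved in Section 5.

## 2. Preliminaries

### 2.1. Exponents

**2.1.1. Notations.** — Throughout, $\varepsilon>0$ is arbitrarily small and $C$ is arbitrarily large. We write $\mathbb H$ for the hyperbolic plane. Let $G=U(V)$, and let $\mathcal T([G])$ be the space of functions of uniform moderate growth.

On a Siegel set we use torus coordinates $t=(t_i)$ with $|t_1|\ge|t_2|\ge\dots\ge1$, and $\delta$ is the modulus of the minimal parabolic subgroup. Let $\mathcal T_e$ be the space of functions whose derivatives are all $\ll\delta(t)^{1/2}|\det t|^e$. The pairing $\mathcal T_e\times\mathcal T_{e'}$ converges if $e+e'<0$. A function is *tempered* if it lies in every $\mathcal T_\varepsilon$.

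Constant terms are normalized. A *piece* of an automorphic form $\varphi$ is the cuspidal support of the $GL_d$ factor of a component of its constant term along a maximal parabolic subgroup. The *centre* of a piece is its average real exponent, and $e(\varphi)$ is the largest centre. The segment $\tau|\cdot|^x+\dots+\tau|\cdot|^y$ is written $[x,y]$.

At a split finite place $v$, put $\nu=|\cdot|_v$ and let $\chi[m]$ denote the character $\chi\circ\det$ of $GL_m$. For almost all such $v$, the component $\tau_v$ is a product of characters $\chi_i$ with exponents in $(-\frac12,\frac12)$. A discrete representation then has as local component the irreducible product of the $\chi_i[b]$ over its blocks. We call this the *local type* of the parameter. In its Jacquet modules, the left factor is supported on a union of initial parts of these segments.

**Lemma 2.1.2.** *Let $\varphi\in\mathcal T([G])$ be a generalized Hecke eigenvector at almost all split places.*

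1. *The function $\varphi$ is an automorphic form, and all its cuspidal components have the same support.*
2. *This support is the sum of the support of a discrete form and of $\sum_{i=1}^k(\Delta_i+\Delta_i^*)$, where $*$ is the conjugate dual and the $\Delta_i$ are segments with centres $e_1\ge\dots\ge e_k\ge0$. We have $k=0$ if $\varphi$ is discrete. Otherwise $\Delta_1$ is a piece and $e_1=e(\varphi)$.*
3. *If the support is that of a discrete parameter and $e(\varphi)<\frac12$, then $\varphi$ is discrete and lies in $\mathcal T_{-1/2+\varepsilon}$.*

*Proof.* 1. Use two places of different residue characteristics. They show that each cuspidal component is finite under a dense subgroup of the split centre, so it is an exponential polynomial. Split places determine the support [Ram]. By §1.1.2, only finitely many infinitesimal characters occur.

2. Take the smallest $d$ at which $e(\varphi)$ is attained. That component is square-integrable modulo the centre on $GL_d$ [MW95, I.4.11], so its support is a segment [MW89]. The unitary factor $\varphi_1$ satisfies $e(\varphi_1)\le e(\varphi)$. Iterate as long as $e\ge0$.

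3. The first step of 2 shows that $e(\varphi)\in\frac12\mathbb Z$. If $e(\varphi)=0$, then 2 produces a repeated block. Hence $e(\varphi)\le-\frac12$, and the bound is [MW95, I.4.1]. ∎

The hypothesis $e(\varphi)<\frac12$ holds if $\varphi$ is tempered. It also holds if, at one split place, all irreducible subquotients have the local type of the parameter.

### 2.2. Fourier coefficients

**2.2.1.** An *automorphic space* is a smooth representation $\mathcal V$ of moderate growth with a continuous equivariant map to $\mathcal T([G])$. Its vectors are called *test data*.

Let $U$ be unipotent, and let $\xi$ be a rational linear form on $\mathfrak u$ such that $[\mathfrak u,\mathfrak u]$ lies in the radical $\mathfrak r$ of $\xi([\cdot,\cdot])$. Let $\omega$ be the associated Schrödinger representation, with theta series $\theta_\phi$. If $R$ normalizes $(U,\xi)$, the functions
$$r\mapsto\delta_U(r)^{-1/2}\int_{[U]}\varphi(ur)\,\overline{\theta_\phi(ur)}\,du$$
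form an automorphic space $F_{\mathfrak u,\xi}\mathcal V$ for $R$, with test data $\mathcal V\widehat\otimes\bar\omega$. The corresponding local functor is written $J$.

If $\mathfrak a\supset\mathfrak r$ is an $R$-stable subspace of $\mathfrak u$, then
$$F_{\mathfrak a,\xi}\mathcal V=F_{\mathfrak u,\xi}\mathcal V\cdot\theta_{\mathfrak a^\perp/(\mathfrak a\cap\mathfrak a^\perp)}.\tag{1}$$
Indeed, by Stone–von Neumann, $\varphi$ expands into theta series on $U$. Integration over $\exp\mathfrak a$ leaves the theta series of the complementary symplectic space. When $\mathfrak a^\perp\subset\mathfrak a$, this is root exchange.

For $S$ semisimple and $f$ of $S$-weight $-2$, we write $F_{S,f}$ when $\mathfrak u=\mathfrak g^S_{\ge1}$. We write $F_f$ when $S=h$ is neutral for $f$. Blocks of size $1$ may be omitted from Jordan types, so that $D_\ell=F_{[\ell]}$.

For a block of size $0$ with multiplicity space $W$, the coefficient is by definition multiplication by the theta series of $W\otimes V$. In that case the expansions below are the classical ones in the mixed model of the Weil representation, and they give the same formulas.

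**2.2.2. Deformation.** — Let $Z$ commute with $(S,f)$, and put $\mathfrak u_s=\mathfrak g^{S+sZ}_{\ge1}$. At a jump $s$, the radical in degree one is $\mathfrak r_s=\mathfrak g_f\cap\mathfrak g_1^{S+sZ}$. Each of $\mathfrak u_{s\pm\varepsilon}+\mathfrak r_s$ contains its orthogonal. By (1), crossing $s$ therefore amounts to a Fourier expansion along $\mathfrak r_s$, which multiplies the normalized coefficient by $\delta_{\mathfrak r_s}^{1/2}$.

We call the characters of $\mathfrak r_s$ *modes*, and view them in the Slodowy slice. Between blocks of sizes $p$ and $q$, the algebra $\mathfrak g_f$ has $h$-weights $-|p-q|-2j$ for $0\le j<\min(p,q)$.

A mode $\xi$ has weight $-1$. One continues with $f+\xi$ until the time $s_1$ at which $\xi$ has weight $-2$. Consider the orthogonal of $\mathfrak u_{s_1-\varepsilon}$ for the new form, modulo $\mathfrak u_{s_1-\varepsilon}$. Taking highest $Z$-weights embeds its associated graded in $\mathfrak r_{s_1}$. So if $\mathfrak r_{s_1}=0$, the term of $\xi$ belongs to $F_{S+s_1Z,f+\xi}\mathcal V$. In general, a further expansion and a theta factor may occur, on subquotients of $\mathfrak r_{s_1}$. Locally, expansions are replaced by filtrations.

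Start from $\Phi\in F_f\mathcal V$, keep only the zero modes, and let $s\to\infty$. We obtain the *main term*
$$\Phi^Z\in\delta_Z^{1/2}\,F_f(\mathcal V_Z).\tag{2}$$
Here $\mathcal V_Z$ is the constant term along $Z$, and $\delta_Z$ is the modulus on the $Z$-positive part of $\mathfrak g_f$. The main term factors equivariantly through the constant term of $\Phi$.

**Lemma 2.2.3.** *Suppose that the non-trivial blocks of $f_1$ have size at least $p$, and that $f_2$ acts on the space $V_1$ of trivial blocks. If the blocks of $f_2$ have size at most $p$, then $F_{f_2}F_{f_1}=F_{f_1+f_2}$. If $f_1=[p^c]$ and $f_2=[p+1]$, this holds up to a theta series on the multiplicity space $W$ of $f_1$.*

*Proof.* Keep both unipotent groups, and deform only the part $\mathrm{Hom}(V_1,V_1^\perp)$ by $h_1+sh_2$ for $0\le s\le1$. A radical requires $sq=p'$, where $q$ is a weight of $h_2$ and $p'$ is a block size of $f_1$. None occurs in the first case. In the second case, one copy of $W$ occurs at $s=1$, and (1) applies. ∎

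**2.2.4. Growth.** — Let $R$ be a product of unitary groups centralizing $(h,f)$. Order the logarithms of all the coordinates of $t$ as $x_1\ge x_2\ge\dots\ge0$. Let $y_p=x_p-x_{p+1}$, and let $Z_p$ scale the first $p$ coordinates. For a set $I$ of indices, let $\Phi^I$ be the main term along $\sum_{p\in I}Z_p$.

**Lemma.** *Suppose there are $\rho_p$ and $A$ such that, for all $I$ and all test data,*
$$\Phi^I(t)\ll\exp\Big(\sum_{p\in I}\rho_py_p+A\sum_{p\notin I}y_p\Big).$$
*Then $\Phi(t)\ll\exp(\sum_p\rho_py_p)$.*

*Proof.* Every root that is positive on $Z_p$ is at least $y_p$ at $t$. Integrate by parts in each expansion of §2.2.2. This shows that $\Phi^I-\Phi^{I\cup\{p\}}$ satisfies the bound for $I$ with an additional factor $e^{-Cy_p}$. Add the indices in decreasing order of $y_p$, and sum the differences. ∎

For $f=[\ell]$, the modulus $\delta_Z$ is $|\det|$ times that of $U(V')$. Hence $D_\ell$ maps $\mathcal T_e$ to $\mathcal T_{e+1/2}$. With Lemma 2.1.2, this proves that periods of discrete forms converge.

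We define $D_{-\ell}$ as the transpose of $D_\ell$, followed by smoothing. Its values are Poincaré series, and it maps $\mathcal T_e$ to $\mathcal T_{e+1/2+\varepsilon}$. Thus $\mathcal P(\varphi,\varphi')=\langle D_\ell\varphi,\varphi'\rangle$ in every corank.

**2.2.5. Changing the corank.** — Fix a place $w$ of $E$ above a split finite place. A space is *unramified at $w$* if it lies in the Bernstein block of the unramified principal series there. Let $\mathrm{CT}$ be the constant term along the stabilizer of an isotropic line, integrated against some $\beta\in C_c^\infty([GL_1])$ whose average over $\mathcal O_w^\times$ is zero. Let $\mathrm{Eis}$ be its transpose.

In the identities for $\mathrm{CT}$ and $\mathrm{Eis}$, here and in §3.2, the test data of the left side map continuously, with dense image, to those of the right side.

**Lemma.** *Let $\ell\in\mathbb Z$.*

1. *If $\mathcal V$ is unramified at $w$, then $\mathrm{CT}\,D_\ell\mathcal V=D_{\ell+2}\mathcal V$.*
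2. *After projection to the block unramified at $w$, we have $D_\ell\,\mathrm{Eis}\,\mathcal V=D_{\ell-2}\mathcal V$.*

*Proof.* The two assertions are transposes of each other. So it suffices to prove 1 for $\ell\ge0$ and 2 for $\ell\ge1$.

1. Deform along the isotropic line. The radicals at $s=\frac12$ and $s=1$ give the constant term. The only other radical is a copy of $E$, at $s=\ell$. Its zero mode is killed by $\beta$. The other modes give $F_{[\ell+2]}$, and their sum over $E^\times$ unfolds the integral over $[GL_1]$. Convolution along the radical localizes the unfolded integral near $1$, which gives the density.

2. Unfold along the orbits of isotropic lines, and let $x$ be the lowest-weight component of a generator. If $fx\ne0$, the character is non-trivial on the unipotent radical of the stabilizer, and the orbit contributes zero. The lines with $x\in V'$ give a pseudo-Eisenstein series on $U(V')$ that is ramified at $w$.

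The remaining lines form one orbit. For $\ell=1$, it gives the Poincaré series $D_{-1}$. For $\ell\ge2$, it is a free orbit of the unipotent radical of the stabilizer of the highest-weight line. It gives $D_{\ell-2}$ of the Fourier transform of the section along that group. Sections supported near a point of this orbit give the density. ∎

## 3. The kernels

### 3.1. Definition

**Lemma 3.1.1.** *Suppose that, at one split place, every irreducible subquotient of $\mathcal V$ is a subquotient of a product of $a$ characters $\chi_i[m_i]$.*

1. *If $f^a\ne0$, then $F_{S,f}\mathcal V=0$.*
2. *Let $f^a=0$. A mode contributes zero if it has a non-zero component involving a block of size $a$. The same holds for a non-zero component of positive $h$-weight between blocks of size $a-1$.*
3. *Let $f^a=0$, and let $Z$ act only on blocks of size $a$. Then $F_{S+sZ,f}\mathcal V$ is independent of $s$, up to a modulus. Elements of $\mathfrak g_f$ of $S$-weight zero and non-zero $Z$-weight act trivially.*

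*The same holds locally.*

*Proof.* By the geometric lemma, a character of a unipotent subgroup occurs only if it is the restriction of an element $n$ of the nilradical of a conjugate of the inducing parabolic. Such an element satisfies $n^a=0$.

In 1, the lowest term of $n^a$ is $f^a$. In 2, we have $n=f+\xi+[f,x]+(\text{higher terms})$, and the lowest term of $n^a$ is $\sum_if^i\xi f^{a-1-i}$. On the Slodowy slice, the kernel of this linear map is $\mathrm{Ext}^1$ over $E[X]/(X^a)$. Between blocks of sizes $p,q$, it has dimension $\min(p,q,a-p,a-q)$. It is zero if $p=a$, and it is the line of weight zero if $p=q=a-1$. Assertion 3 follows from 2. ∎

**3.1.2.** Fix a conjugate self-dual cuspidal $\tau$ on $GL_a$, and an irreducible discrete representation $\Theta$ of some $U(\mathbb V)$ with parameter $\tau[m]$.

Its pieces are sums of twists of $\tau$, and they are locally unions of initial segments. So the constant term along $GL_d$ vanishes unless $d=as$. In that case it lies in $\tau[s]|\cdot|^{-(m-s)/2}\otimes\Theta^-$, where $\Theta^-$ has the local type of $\tau[m-2s]$. Taking highest derivatives [BZ] shows that $F_{[a]}\Theta$ has the local type of $\tau[m-1]$.

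Let $f\in\mathfrak u(\mathbb V)$ have blocks of sizes $a$, $a-1$ and $1$, with multiplicity spaces $Y$, $W$ and $V$. Put $c=\dim W$ and $n=\dim V=c+ab$. The *kernel of degree $b$* is the space
$$K=K_{W,V}=F_f\Theta\big|_{U(W)\times U(V)}.$$
We divide it by the character of $U(W)$ whose base change is the central character of $\tau$. By Lemma 2.2.3, we may take the coefficient along $Y$ first. So in computations we may assume $Y=0$ and $m=c+b$.

### 3.2. Constant terms and local matching

**Proposition 3.2.1.** *Let $X\subset V$ be isotropic of dimension $d$.*

1. *The constant term of $K$ along $X$ is a sum over the maps $\xi:X^*\to W$ with isotropic image. The term $\xi=0$ is the main term. Each term is invariant under the unipotent radicals of the stabilizers of $\ker\xi$ and $\operatorname{im}\xi$. If $\xi$ is injective, the term belongs to $K_{W^-,V^-}$, where $W=W^-\oplus\mathbb H^d$ and $V=V^-\oplus\mathbb H^d$.*
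2. *For $d=1$, we have $\mathrm{CT}^VK=\mathrm{Eis}^WK_{W^-,V^-}$ and $\mathrm{CT}^WK=\mathrm{Eis}^VK_{W^-,V^-}$.*

*Proof.* Deform along $X$. Apart from the radicals giving the constant term, there is only $\mathrm{Hom}(W,X)$, at $s=a-1$. Its modes reach weight $-2$ at $s=a$. If the image of $\xi$ is not isotropic, then $(f+\xi)^a\neq0$. Otherwise $f+\xi$ has $2\operatorname{rk}\xi$ blocks of size $a$, and Lemmas 3.1.1 and 2.2.3 give 1. The first identity of 2 follows by unfolding, as in §2.2.5.

For the second identity we may assume $a\ge3$, since the situation is symmetric for $a\le2$. Deform along an isotropic line $X\subset W$. The radicals are:

* $\mathrm{Herm}(X)$, at $s=j+\frac12$ for $0\le j\le a-2$;
* $\mathrm{Hom}(W^-,X)$, at $s=2j+1$ for $0\le j\le a-2$;
* $\mathrm{Hom}(V,X)$, at $s=a-1$.

Those with $j=0$ give the constant term. Up to $s=a-1$, those with $j\ge1$ have only their zero mode, by Lemma 3.1.1. We get a sum over $\xi\in V$, in which $\xi=0$ gives a vanishing main term.

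For $\xi\ne0$, continue to $s=a$. The only possible radical there is $\mathrm{Hom}(W^-,X)$. The $GL_1$ stabilizing $\xi$ acts on it with a single non-zero weight, so no theta factor occurs. If $\xi$ is anisotropic, then $(f+\xi)^a\ne0$. If $\xi$ is isotropic, then $f+\xi$ has two blocks of size $a$, and we conclude as before. ∎

**Proposition 3.2.2.** *At a split place, let $\Theta_v=\chi_1[m_1]\times\dots\times\chi_a[m_a]$ and $\omega=\prod_i\chi_i$. If $\pi^\vee\omega\otimes\Pi$ is an irreducible subquotient of $J_{[(a-1)^c]}\Theta_v$, then*
$$\operatorname{supp}\Pi=\operatorname{supp}\pi+\sum_i\chi_i[m_i-c].$$

*Proof.* For $a=1$, see [Mín]. Let $a\ge2$, and argue by induction on $n$.

Let $n=0$. A flag contributes to the geometric lemma only if its $h$-graded flag is lowered by $f$. Such graded flags correspond to flags in $W$ with quotients of dimensions $c-m_i$, and each of them comes from a single $U$-orbit. So $J\Theta_v$ is zero or is induced from characters $\omega\chi_i^{-1}\nu^{x_i}$ of $GL_{c-m_i}$, where the $x_i$ do not depend on the $\chi_j$. The involution $g\mapsto{}^tg^{-1}$ shows that $x_i=0$.

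Let $n>0$. Take a Jacquet module of $\Pi$ whose first factor is a supercuspidal representation of $GL_d$. The local form of Proposition 3.2.1 leaves two cases.

*Case $\xi=0$.* Then $d=1$, and the twist in (2) comes from $\mathrm{Hom}(W,X)$. For some $i$, the factor $GL_1$ receives $\chi_i\nu^{-(m_i-c-1)/2}$. The character $\chi_i[m_i]$ is replaced by $\chi_i\nu^{1/2}[m_i-1]$, and $\pi$ is unchanged.

*Case $\xi$ injective.* Deform to infinity. The expansions are along $\mathrm{Hom}(W,X)$, two copies of $\mathrm{Hom}(V^-,X)$, and $a-1$ copies of $\mathrm{Hom}(W^-,X)$. The normalizations of the Jacquet functor and of the induction on $GL(W)$ absorb one copy each of $\mathrm{Hom}(V^-,X)$ and $\mathrm{Hom}(W^-,X)$. The remaining modulus cancels the shift $\nu^{d/2}$ of the $d$-fold highest derivative, and the diagonal $GL_d$ acts by $\omega$. So the same supercuspidal representation is removed from $\pi$ and $\Pi$, and each $m_i$ is replaced by $m_i-d$.

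In both cases the induction hypothesis gives the formula. ∎

These filtrations are finite. Hence, on the unramified block, a fixed power of the ideal of the Bernstein centre defined by this relation annihilates $K$.

### 3.3. Regularization

Let $b\ge0$. Fix a split place $v$, not below $w$, at which $\Theta$ has its local type. Let $\chi_1$ be the character of $\tau_v$ with the largest exponent, which is non-negative.

Let $z_b$ be an element of the Bernstein centre at $v$, supported on the unramified block, that vanishes there exactly on the supports containing $\chi_1\nu^{(b+1)/2}$. By Proposition 3.2.2, it has the same zeros on $K$ whether it acts on $W$ or on $V$. It acts by a non-zero scalar on discrete forms that are unramified at $v$ and whose blocks have size at most $b+1$.

**Proposition 3.3.1.** *Replace $z_b$ by a fixed power. On Siegel sets of $U(W)\times U(V)$, the functions in $z_bK$ satisfy*
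$$\Phi(t,t')\ll\delta(t)^{1/2}\delta(t')^{1/2}|\det t'|^\varepsilon\min\big(1,|\det t'|/|\det t|\big)^C.$$

*Proof.* Let $Z_p$ move $i$ coordinates of $W$ and $j$ coordinates of $V$. It moves $(a-1)i+j$ coordinates of $\mathbb V$. So the main term vanishes unless $j=i+as$ with $s\in\mathbb Z$. It then involves a kernel of degree $b-2s$ on the remaining spaces. By (2), its exponent relative to the two moduli is
$$\tfrac12\big((a-2)i(c-i)+jc+in-2ij\big)-\tfrac12a(i+s)(c+b-i-s)=-\tfrac12as(b-s).$$
This is non-positive for $0\le s\le b$.

If $s<0$, the support on $V$ contains $\tau_v[b-2s]$. If $s>b$, the support on $W$ contains $\tau_v[2s-b]$. In both cases $z_b$ kills every $\Phi^I$ with $p\in I$, so $\rho_p$ may be taken arbitrarily negative. Apply §2.2.4, and note that $\log(|\det t|/|\det t'|)=\sum_p(i-j)y_p$. ∎

Let $\theta$ be the operator from $U(W)$ to $U(V)$ defined by a function in $z_bK$, and let $\theta^*$ be its adjoint. The notation $\theta\mathcal V$ refers to all such functions. The bound has three consequences.

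* The operator $\theta$ is defined on $\mathcal T([U(W)])$, and it preserves tempered functions.
* The operator $\theta^*$ maps discrete forms into $\mathcal T_{-1/2+\varepsilon}$.
* We have $\langle\theta\pi,\varphi\rangle=\langle\pi,\theta^*\varphi\rangle$ for $\pi$ tempered and $\varphi$ discrete.

By Lemma 2.1.2 and Proposition 3.2.2, $\theta$ maps $\mathcal A_M(W)$ to $\mathcal A_{M+\tau[b]}(V)$ whenever that parameter is discrete. Likewise, if $\varphi\in\mathcal A_N(V)$ and $\theta^*\varphi\ne0$, then $N=N'+\tau[b]$ and $\theta^*\varphi\in\mathcal A_{N'}(W)$.

### 3.4. The seesaw

**Proposition 3.4.1.** *Let $K_{W,V}$ have degree $b\ge1$, let $(V,V')$ have corank $\ell$, and let $Y$ have large Witt index. There is a pair $(W,W')$ of corank $\ell-a$ and a kernel $K'$ on $(W',V')$ of degree $b-1$, possibly zero, with the following property. Let $\mathcal V\subset\mathcal A_M(W)$ be unramified at $v$ and $w$, where the blocks of $M$ have size at most $b+1$. After projection to the block unramified at $w$, the spaces*
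$$z_{b-1}D_\ell(\theta\mathcal V)\qquad\text{and}\qquad\theta'(D_{\ell-a}\mathcal V)$$
*have the same closure in $\mathcal T_\varepsilon$. Conversely, every $(W,W')$ and every $K'$ whose space $Y$ has large Witt index arise in this way. The lines of the two pairs determine each other.*

*Proof.* We first prove the following identity of spaces of functions on $U(W)\times U(V')$, projected to the block unramified at $w$:
$$D^V_\ell K=D^{W'}_{a-\ell}K'.\tag{3}$$

For $\ell=a-1$, Lemma 2.2.3 identifies the left side with the restriction of the kernel in which a line is added to $W$. For $\ell=a$, it identifies the left side with a theta series on $W$ times the kernel in which a line is added to $Y$. These are (3), and they cover both parities of $\ell$.

To pass from $\ell$ to $\ell+2$, apply $\mathrm{CT}$ in the variable $V'$ and keep the variable $W$ unramified at $w$. By Proposition 3.2.2, the variable $V$ is unramified too, so the left side becomes $D_{\ell+2}K$ by §2.2.5. By Proposition 3.2.1 and §2.2.5, the right side becomes
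$$D_{a-\ell}\,\mathrm{Eis}^{W'}K'^-=D_{a-\ell-2}K'^-.$$
This is zero if $W'$ is anisotropic.

To pass from $\ell$ to $\ell-2$, apply $\mathrm{CT}$ in the variable $W$ and keep $V'$ unramified. The left side becomes $D_\ell\,\mathrm{Eis}^VK^-=D_{\ell-2}K^-$, and the right side becomes $D_{a-\ell+2}K'$.

Each step changes $Y$ by a hyperbolic plane at most. So any prescribed $K$ or $K'$ is reached from one of the two initial cases. The test data of that initial case map with dense image to those of both sides of (3).

Now apply $z_b$ on $W$ and $z_{b-1}$ on $V'$, and integrate against $\pi\in\mathcal V$. Both $z_bK$ and $z_{b-1}K'$ decrease rapidly in their first variable. The left side gives $z_{b-1}D_\ell\theta\pi$. On the right side, $z_b$ moves to $\pi$, where it is a non-zero scalar, and we get $\theta'D_{\ell-a}\pi$. Both expressions depend continuously on the test data, by §2.2.4 and Proposition 3.3.1. ∎

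## 4. Eisenstein series and density of the lifts

### 4.1. Residues

Let $\Pi\subset\mathcal A_M(V)$ be irreducible. Suppose that $M$ contains $\tau[b]$ with $b\ge1$, and that all its blocks have size at most $b+1$. Put $x=(b+1)/2$ and $y=x+r-1$, with $r\ge1$.

Let $E(u)$ be the Eisenstein series on $U(V\oplus\mathbb H^{ar})$ induced from $\Delta|\cdot|^u\otimes\Pi$, where $\Delta$ is the Speh representation with support $[x,y]$. Let $P$ be the inducing parabolic subgroup and $\mathcal M(u)$ the intertwining operator. By [MW95, II.1.7], the pieces at $u=0$ have the form
$$[x,x+j-1]+[-y,-y+s-1]+\sigma,\qquad j+s\le r,\tag{4}$$
where $\sigma$ is empty or is a piece of $\Pi$.

**Proposition 4.1.1.** *The series $E(u)$ has at most a simple pole at $u=0$, and its residue is discrete. If all the blocks of $M$ have size at most $b$, then $\mathcal M(u)$ has a pole at $0$.*

*Proof.* A polar coefficient has the support of the discrete parameter $M-\tau[b]+\tau[b+2r]$. If it is not discrete, Lemma 2.1.2 gives a piece $\Delta_1$ that is a segment of positive centre.

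In (4), this forces $s=0$ and $j>0$. It also forces $\sigma=\emptyset$, because $\sigma$ would be a segment $[x',x-1]$ with $x'\ge1-x$, whose centre is not negative. So $\Delta_1=[x,y']$.

Suppose $y'<y$. The rest of the support contains the exponent $y$ but not $y'$. The exponent $y$ must then lie in a later segment, whose centre is larger. This is impossible. Hence $\Delta_1=[x,y]$. But this piece comes only from the identity term of the constant term, which has no pole.

So all polar coefficients are discrete. A multiple pole would give a Jordan block for the Casimir operator in $L^2$, so the pole is at most simple.

The unramified factor of $\mathcal M(u)$ is $L^S(x+u,\tau\times M^\vee)/L^S(y+1+u,\tau\times M^\vee)$, times convergent Euler products. If the sizes are at most $b$, all the arguments have real part at least $1$, and $\tau[b]$ contributes a pole. At the places of $S$, sections supported in the open cell make the local integrals non-zero. ∎

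**Proposition 4.1.2.** *Let $r=1$. Suppose that the $\tau|\cdot|^{-x}$ component of the constant term along $P$ of some discrete form $\varphi$ lies in $\tau|\cdot|^{-x}\otimes\mathcal A_M(V)$ and is not orthogonal to $\tau|\cdot|^{-x}\otimes\Pi$. Then $\mathcal M(u)$ has a pole at $0$.*

*Proof.* We use the expansion of truncated inner products [JLR], [Lap]. For generic $u$ and a section $\phi$,
$$\langle\Lambda^TE(\phi,u),\varphi\rangle=\sum_{Q,\lambda}p_{Q,\lambda}(T,u)\,e^{\langle\lambda,T\rangle}.$$
Here $\lambda$ is the sum of an exponent of each form along the parabolic subgroup $Q$. The polynomial $p_{Q,\lambda}$ is built from the regularized inner products of the corresponding components on the factors of the Levi subgroup. Such a product is invariant if no sum of exponents along a maximal parabolic subgroup of that factor vanishes. It is then zero when the Hecke eigenvalues differ. This kills the term of the whole group.

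Consider another term with $\lambda=0$ at $u=0$. The pieces of $\Pi$ and $\varphi$ have negative centres, so the first block of $Q$ contains $\tau|\cdot|^{x+u}$. If that block is larger than $GL_a$, the term vanishes for generic $u$ by the same rule. Otherwise the first block of $\varphi$ is $\tau|\cdot|^{-x}$. Then $Q=P$, since a second block would have a negative exponent.

So the part of the residue at $u=0$ that is independent of $T$ is a non-zero multiple of $\langle\phi,\varphi_P\rangle$. Hence $E(u)$ has a pole.

Now take for $\varphi$ the residue of $E(\phi,u)$. The residue of the left side is $\langle\Lambda^T\varphi,\varphi\rangle$, whose constant part is $\|\varphi\|^2$. Therefore $\varphi_P$ has a non-zero $\tau|\cdot|^{-x}$ component. That component is the residue of $\mathcal M(u)\phi$. ∎

### 4.2. Density of the lifts

**Proposition 4.2.1.** *Let $\tau[b]$ be a block of maximal size of $M$. The spaces $\theta\mathcal A_{M-\tau[b]}(W)$ span a dense subspace of $\mathcal A_M(V)$, as $\Theta$ and $W$ vary. We may require $Y$ to have arbitrarily large Witt index.*

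*Proof.* It suffices to show that every irreducible $\Pi\subset\mathcal A_M(V)$ has $\theta^*\Pi\neq0$ for some kernel. Put $n=\dim V$ and $c=n-ab$, and take $r$ large. Let $\mathcal E\ne0$ be the residue given by Proposition 4.1.1.

At almost all split places, $\mathcal E_v=\tau_v[b+2r]\times\pi_v$, where $\pi_v$ is a representation of $GL_c$. A piece containing $\tau|\cdot|^x$ would therefore contain $[-y,x]$. So $j=0$ in (4).

*Step 1: a function on $U(\mathbb H^r)$.* Let $f=[a^{2r}]$, with multiplicity space $\mathbb H^r$, and let $\Phi\in F_f\mathcal E$. Let $Z$ be the cocharacter of the Siegel parabolic subgroup of $U(\mathbb H^r)$. We apply §2.2.4 to $\Phi(Z(t),g)$, with $g\in U(V)$. By (2), there are two kinds of directions.

* If $Z_p$ moves only coordinates of $V$, the piece (4) is twisted by $|\det|^r$. If $\sigma\ne\emptyset$ or $s>b$, the support on $V$ at $v$ contains one of finitely many characters of exponent at least $x$. Otherwise the exponent is $-\frac12as(b-s)\le0$.
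* Suppose that $Z_p$ also involves $Z$. If $s<r$, the support on $V$ contains $\tau_v|\cdot|^x$. If $s=r$, the exponent is at most $\frac12(ar^2+rn)-\frac12ar(b+r)=\frac12rc$.

So there is a multiple $z$ of $z_b$, acting on $V$ and non-zero on $\Pi$, such that $z\Phi(Z(t),g)$ is bounded by $|t|^{rc/2+\varepsilon}$ times a tempered function of $g$. For $\varphi\in\Pi$, put $\Phi_\varphi(h)=\langle z\Phi(h,\cdot),\varphi\rangle$.

Fix a small $\eta>0$. In the region $\|g\|\le|t|^{\eta}$, we may replace $\Phi$ by its main term. The complementary region contributes $o(|t|^{rc/2})$, because $\varphi\in\mathcal T_{-1/2+\varepsilon}$. Therefore $|t|^{-rc/2}\Phi_\varphi(Z(t))$ tends to the pairing of the main term with $\varphi$.

This limit is a non-zero functional. Indeed, the constant term of $\mathcal E$ along $P$ contains $\Delta^*\otimes\Pi$, and $\Delta^*$ has a non-zero coefficient of type $[a^r]$ [JL]. At a second split place $v'$, the Siegel parabolic subgroup acts on the functional by a character of modulus $|\det|^{c/2}$.

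*Step 2: the rank.* The space generated by the $\Phi_\varphi$ thus has an irreducible subquotient $\rho$ of $GL_{2r}(F_{v'})$ supported on two segments of length $r$, with centres $\pm(r-c)/2$. This support has only $2r-c$ distinct exponents. So no Zelevinsky segment of $\rho$ is longer than $2r-c$.

The wave front orbit of $\rho$ is the transpose of the partition formed by its segment lengths [Zel]. It therefore dominates $[2^c,1^{2r-2c}]$, and $J_{[2^c]}\rho\ne0$ by [GGS, Theorem E].

Let $X\subset\mathbb H^r$ be isotropic of dimension $c$. We claim that some $\Phi_\varphi$ has a non-zero Fourier coefficient along $\mathrm{Herm}(X)$ for a non-degenerate $\xi$. Otherwise, every Schwartz function on $\mathrm{Herm}(X)(F_{v'})$ with Fourier transform supported on invertible matrices would act by zero. This contradicts $J_{[2^c]}\rho\ne0$.

*Step 3: the kernel.* Deform along $X$. The mode $\xi$ occurs at $s=\frac12$ and reaches weight $-2$ at $s=1$. There the pair is neutral, and $f+\xi$ has type $[(a+1)^c,a^{2r-2c},(a-1)^c]$. For $a\ge2$, the group $U(V)$ acts trivially on the theta factor of §2.2.2. For $a=1$, that factor provides the blocks of size $0$. By Lemma 2.2.3, the coefficient is, as a function on $U(V)$, an element of
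$$F_{[a^{2r-2c},(a-1)^c]}\big(F_{[(a+1)^c]}\mathcal E\big).$$

It remains to show that $F_{[(a+1)^c]}\mathcal E=D_{a+1}^c\mathcal E$ has the local type of $\tau[b+2r-c]$. For an irreducible representation $\rho$ of $GL_d$, let $\kappa(\rho)\ge0$ be $d$ minus the total length of its $a$ longest segments. We have $\kappa(\mathcal E_v)=c$.

Locally, $D_{a+1}\rho$ is filtered by products of $\nu^{1/2}\rho^{(k)}$, for $k\ge a+1$, with Gelfand–Graev representations [BZ]. A derivative shortens each segment by at most one. Passing to constituents can only increase the total length of the $a$ longest segments [Zel]. So each $D_{a+1}$ lowers $\kappa$ by at least one.

After $c$ steps, equality must have held at every step. Hence all $a$ long segments were shortened each time, and none was joined to another segment. This is the required local type.

By Lemma 2.1.2, the space $F_{[(a+1)^c]}\mathcal E$ consists of discrete forms. One of its irreducible summands is the required $\Theta$, with $Y=\mathbb H^{r-c}$. ∎

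## 5. Proofs of the main theorems

### 5.1. Relevance

We argue by induction on $\dim V+\dim V'$. By symmetry, we may assume that the largest size $b$ of a block of $M$ or $N$ is attained by a block $\tau[b]$ of $M$.

By Proposition 4.2.1 and continuity, $\mathcal P(\theta\pi,\varphi')\ne0$ for some $\pi\in\mathcal A_{M-\tau[b]}(W)$ and $\varphi'\in\mathcal A_N(V')$. We take $Y$ of very large Witt index, in terms of the dimensions, and we choose $v,w$ where everything is unramified.

The element $z_{b-1}$ acts on $\varphi'$ by a non-zero scalar. So Proposition 3.4.1 gives, for suitable test data,
$$0\ne\langle\theta'D_{\ell-a}\pi,\varphi'\rangle=\mathcal P(\pi,\theta'^*\varphi').\tag{5}$$
By §3.3, we have $N=N'+\tau[b-1]$ and $\theta'^*\varphi'\in\mathcal A_{N'}(W')$. By induction, $(M-\tau[b],N')$ is relevant and satisfies (L). Adding $\tau$ to $A_{b-1}$ shows that $(M,N)$ is relevant.

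### 5.2. The central value

It remains to prove that $L(\frac12,\tau\times\tau'^\vee)\ne0$ for each block $\tau'[b]$ of $N$. Put $n=\dim V'$.

**5.2.1. Enlarging the blocks.** — By (5), $\theta'$ is non-zero on $\mathcal A_{N'}(W')$. Apply Proposition 4.2.1 repeatedly. We get lifts $\theta_1,\dots,\theta_p=\theta'$, starting from the trivial group, such that
$$\theta_p\cdots\theta_1(1)\ne0.$$
They are attached to representations of dimensions $a_i$, and their degrees satisfy $b_1\le\dots\le b_{p-1}\le b_p+1$. Put $\ell=\sum_ia_i$.

Start from the pair of zero spaces, and apply the converse part of Proposition 3.4.1 successively, in coranks $a_1,\ a_1+a_2,\ \dots,\ \ell$. We obtain lifts $\theta_i^+$ of degrees $b_i+1$ such that the closure of $D_\ell\big(\theta_p^+\cdots\theta_1^+(1)\big)$ contains $\theta_p\cdots\theta_1(1)$. The line defining $D_\ell$ can be prescribed.

Repeat this $2j$ times, with alternately opposite lines. Choose $j$ so that $k=b-1+2j$ exceeds $n+a$. We get a space $\mathcal W$ of discrete forms on some $U(W_0)$, with blocks of size at most $k+1$, and a lift $\theta$ attached to $\tau$ of degree $k$. The parameter of $\theta\mathcal W$ contains $\tau[k]$ and $\tau'[k+1]$.

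By Lemma 2.2.3, some irreducible summand $\Pi$ of $\theta\mathcal W$ has $F_{[\ell^{2j}]}\Pi\ne0$, with split multiplicity space. Almost all split components of $\Pi$ are products of $\ell$ characters. By Lemma 3.1.1, this coefficient equals its main term. So $\Pi$ has a non-zero constant term along $GL_{\ell j}$. Hence it embeds in
$$\mathrm{Ind}\big(\tau_1|\cdot|^{z_1}\otimes\dots\otimes\tau_q|\cdot|^{z_q}\otimes\sigma_0\big),\tag{6}$$
where the $\tau_i$ are unitary cuspidal, $|z_i|\le k/2$, and $\sigma_0$ is cuspidal on a space of dimension at most $n$.

**5.2.2. Existence of a pole.** — Put $x=(k+1)/2$. Let $\theta^+$ be the lift of degree $k+2$ obtained from the same $\Theta$ by removing a hyperbolic plane from $Y$. We regularize it by $z_kz_{k+2}$ on $W_0$. We compute the $\tau|\cdot|^{-x}$ component of the constant term of the discrete space $\theta^+\mathcal W$ along $GL_a$, using Proposition 3.2.1.

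* The terms with $0<\operatorname{rk}\xi<a$ are orthogonal to the cuspidal representation $\tau$.
* For $\xi$ injective, the support on $GL_a$ at $v$ is contained in the support on $W_0$, by the proof of Proposition 3.2.2. The character of lowest exponent in $\tau_v|\cdot|^{-x}$ does not occur in $\mathcal W$. So an element of the Bernstein centre kills these terms without killing the component we want.
* By Lemma 3.1.1, the main term gives $\tau|\cdot|^{-x}\otimes\theta\mathcal W$.

By Proposition 4.1.2, the intertwining operator on $\mathrm{Ind}(\tau|\cdot|^s\otimes\Pi)$ has a pole at $s=x$.

**5.2.3. Conclusion.** — Through (6), this operator is the restriction of a product of cuspidal intertwining operators. The one for $\tau|\cdot|^s\otimes\sigma_0$ converges at $s=x$, since $x>(n+a)/2$. The others are operators for general linear groups, at the points $s\pm z_i$, whose real parts are at least $\frac12$.

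By [MW89], each of these is a holomorphic operator times $L(s\pm z_i,\tau\times\tau_i^\vee)/L(1+s\pm z_i,\tau\times\tau_i^\vee)$. The denominators do not vanish. The blocks of $\sigma_0$ have size less than $k$, so the extreme exponents of $\tau[k]$ and $\tau'[k+1]$ occur among the $\pm z_i$.

Exactly one numerator has a pole at $s=x$. It comes from $\tau[k]$, and it is simple. The block $\tau'[k+1]$ contributes the factor $L(\frac12,\tau\times\tau'^\vee)$. Since the product has a pole, this factor is non-zero. Theorem 1.2.2 is proved. ∎

### 5.3. Proof of Theorem 1.2.3

**5.3.1. The parameters.** — Fix a non-split finite place $v_0$. Every conjugate-symplectic character of $E_{v_0}^\times$ is the component of a conjugate-symplectic Hecke character $\sigma$ with $L(\frac12,\sigma)\ne0$. To see this, choose a Hermitian line whose local Weil representation contains the given character. Take a non-zero theta series on $[U_1]$ of that local type, expand it in characters, and apply Theorem 1.2.2 to $U_1\times U_1$.

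Choose such characters $\sigma_1,\sigma_2,\sigma_3$ with distinct components at $v_0$, and with opposite local root numbers for $\sigma_{1,v_0}$ and $\sigma_{2,v_0}$.

The product of the groups $U_1(F_v)$ over the non-split places is compact and embeds in $[U_1]$. So there is a conjugate-symplectic Hecke character $\tau$ that equals $\sigma_2$ at $v_0$ and equals $\sigma_1$ at all other non-split places. Its global root number is $-1$, so it differs from the $\sigma_i$. Put
$$M=\sigma_1+\sigma_2+\sigma_3+\tau,\qquad N=\mathbf 1+\tau[2].$$
These parameters are discrete and relevant, with $A_0=\sigma_1+\sigma_2+\sigma_3$, $B_0=\mathbf 1$ and $B_1=\tau$. They satisfy (L).

**5.3.2. Vanishing of the period.** — Suppose the period is non-zero on an irreducible $\Pi\subset\mathcal A_M(V)$. Remove the block $\tau[2]$ as in §5.1. By (5), $\Pi$ has an ordinary theta lift $\pi'$ to some $U_3$, with parameter $\sigma_1+\sigma_2+\sigma_3$. Moreover, $\pi'$ has a non-zero Fourier–Jacobi period against the character of $U_1$ with parameter $\mathbf 1$.

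Let $e_{\sigma_i}$ and $e_\tau$ be the generators of the component groups. Apply the local Gan–Gross–Prasad theorem ([GI], with [GGP12, §19]). It shows that the character of $\pi'_{v_0}$ sends $e_{\sigma_1}+e_{\sigma_2}$ to the product of the two local root numbers, which is $-1$. The local theta correspondence between $U_3$ and $U_4$ preserves this value [GI, Theorem 4.4]. Since $\tau_{v_0}=\sigma_{2,v_0}$, the character of $\Pi_{v_0}$ sends $e_{\sigma_1}+e_\tau$ to $-1$.

At every other place, $e_{\sigma_1}+e_\tau$ has trivial image in the local component group. So the global character of $\Pi$ is non-trivial. This contradicts the multiplicity formula for the generic parameter $M$ [CZ]. ∎
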